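\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[Expansive diffeomorphisms of simply connected manifolds]{Expansive Diffeomorphisms of Simply Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are simply connected closed manifolds that carry expansive diffeomorphisms, in dimension $24$ and in every dimension at least $30$. The examples are quasi-Anosov, so they remain expansive under $C^1$ perturbation. They are obtained by gluing a hyperbolic attractor with self-dual homotopy data to its own inverse.
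\end{abstract}

\maketitle

\section{Introduction.}

A homeomorphism of a compact metric space is \emph{expansive} if there is $\delta>0$ such that the orbits of any two distinct points are, at some time, more than $\delta$ apart. Anosov and pseudo-Anosov maps are the basic examples. The question of which closed manifolds carry such maps has been studied along three lines:

-- For surfaces the answer is complete. Expansive homeomorphisms are pseudo-Anosov, and the sphere has none \cite{Hiraide}, \cite{Lewowicz}.

-- In higher dimensions, additional hypotheses on recurrence and on codimension force the manifold to be a torus \cite{Vieitez}, \cite{ABP}.

-- Ma\~n\'e identified the $C^1$ interior of the set of expansive diffeomorphisms with the quasi-Anosov class \cite{Mane1}. Franks and Robinson found a member of this class which is not Anosov, on a connected sum of two $3$-tori \cite{FR}. In dimensions three and four, strong restrictions on the fundamental group are known \cite{RUV}, \cite{FRH}.

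In all these examples the fundamental group is infinite. To our knowledge, it has remained open whether any simply connected closed manifold of positive dimension carries an expansive homeomorphism. The best known instance of the problem is that of $S^3$, see \cite{LC}. The nearest positive result is the construction of partially hyperbolic diffeomorphisms of simply connected manifolds in \cite{GOR}. We show that expansive examples exist.\medskip

The plan is related to the duality in Cornea's paper \cite{Cornea}. There, the attractor-repeller data of a flow and of its inverse are shown to be Spanier-Whitehead duals, up to a twist by a bundle, and to behave well under suspension by a linear flow. (For homological duality in discrete time see \cite{HLR}.) Thus an attractor and the complementary repeller cannot be chosen independently. For expansiveness we need the stable sets of the attractor and the unstable sets of the repeller both to be small. We therefore take the repeller to be the attractor run backwards, and face two problems.

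\begin{itemize}
\item Find a simply connected attractor, with stable dimension less than half the ambient one, whose homotopy data agree with those of the inverse.
\item Glue the two halves so that stable and unstable directions are nowhere tangent.
\end{itemize}

Suspension enters in both. One contracting disc, shared by many copies of a three-dimensional model, turns homotopies into isotopies at a fixed cost in dimension. One additional expanding line removes a twist, an Euler class, which obstructs the gluing. This resembles the suspension of flows, but no theorem of \cite{Cornea} is needed in the proofs.

The results are as follows.
\begin{itemize}
\item A simply connected $3$-manifold with boundary has a hyperbolic self-immersion, with two expanding directions, whose action on homology is invertible and conjugate to its inverse (Proposition \ref{model}).
\item For $n=24$ and for all $n\geq 30$, some simply connected closed $n$-manifold carries a $C^\infty$ quasi-Anosov, hence expansive, diffeomorphism (Theorem \ref{main}).
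\end{itemize}
The examples have wandering points and are not Anosov. We do not settle the case of spheres.

The work closest in spirit is \cite{FR}, where an attractor is also glued to its inverse. Expanding immersions of branched manifolds are due to Williams \cite{Williams}, and exotic ones were built by Farrell and Jones \cite{FJ}. Our use of a torus bundle with hyperbolic fibre map follows \cite{GOR}. Lemma \ref{separate} is a corrugation argument of the kind found in \cite{Gromov} and \cite{RS}.

The second section collects standard material. The third constructs the three-dimensional model, proves a lemma on plane fields, and then proves the theorem.

\section{Preliminaries.}

Maps and manifolds are $C^\infty$ unless stated otherwise. Two plane fields are \emph{independent} if their intersection is zero at every point.

\subsection{Quasi-Anosov diffeomorphisms.}\label{qa}
A diffeomorphism $G$ of a closed manifold is \emph{quasi-Anosov} if $\sup_{j\in\Z}|DG^jv|=\infty$ for every tangent vector $v\neq0$. By compactness there is then an $N$ with $\max_{|j|\leq N}|DG^jv|\geq3|v|$ for all $v$. Hence, for some $\delta>0$,
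$$d(x,y)\leq\delta\quad\Longrightarrow\quad\max_{|j|\leq N}d(G^jx,G^jy)\geq2d(x,y).$$
If two orbits stay $\delta$-close, the supremum of their distances is at least twice itself, so it is zero. Thus $G$ is expansive. The same argument applies to all diffeomorphisms $C^1$-close to $G$.

\subsection{Embeddings and suspension.}
Let $W$ be a compact oriented manifold with boundary, possibly with corners. Denote by $\cE(W)$ the monoid of isotopy classes of orientation preserving embeddings $W\to W$. Since $W$ can be shrunk into its interior, rounding corners does not affect $\cE(W)$.

\begin{lem}\label{emb}
Let $P$ be a compact oriented $3$-manifold with boundary which is homotopy equivalent to a wedge of $2$-spheres, and let $c\geq4$.

a. For $j=1,2$ the natural map $\cE(P^j\times D^c)\to[P^j,P^j]$ is bijective.

b. Let $V$ be $P^k\times D^c$ with rounded corners. An invertible element of $\cE(V)$ is represented by a diffeomorphism of $V$. If $F:V\to\Int V$ represents it, then $V-\Int F(V)\cong\partial V\times[0,1]$.
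\end{lem}

\begin{proof}
a. The manifold $W=P^j\times D^c$ is parallelizable. By immersion theory \cite{Phillips}, regular homotopy classes of orientation preserving immersions $W\to\Int W$ correspond to $[W,W]\times[W,SO(3j+c)]$. The second factor is trivial, because the reduced cohomology of $W$ lies in degrees $2$ and $4$, where the homotopy groups of $SO(3j+c)$ vanish. Now $W$ has a spine of dimension $2j$, and $3j+c\geq4j+2$. A generic immersion, or a generic regular homotopy, therefore has no double points on the spine, nor on a small neighborhood of it. Shrink $W$ into that neighborhood.

b. The spine of $V$ has codimension at least three and $F$ is a homotopy equivalence. So $V-\Int F(V)$ is a simply connected $h$-cobordism of dimension at least seven. It is a product \cite{Milnor}, and stretching $F(V)$ across it gives a diffeomorphism.
\end{proof}

\subsection{Branched coverings.}

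\subsubsection{Cross-gluing.}
Take branched maps from two oriented surfaces $Y$, $Y'$ to a sphere. Take an arc in each surface, with no critical point in its interior, so that both arcs are mapped homeomorphically onto the same arc. Cutting along the two arcs and regluing crosswise gives a branched map defined on $Y\#Y'$. Local degrees add at the two endpoints and are unchanged elsewhere. There is still such an arc between these endpoints, so the operation can be repeated.

\subsubsection{Latt\`es maps.}
Let $S$ be the quotient of the torus $\mathbf{C}/\Z[e^{2\pi i/3}]$ by the rotations of order three. It is a Riemann sphere with a flat cone metric, the double of an equilateral triangle with vertices $v_1,v_2,v_3$. Fix disjoint closed metric discs $\Delta_i$ of radius $r$ about the $v_i$, and put $S^\circ=S-\bigcup\Int\Delta_i$.

Multiplication by an integer $m\geq2$ induces the Latt\`es map $R_m:S\to S$, which multiplies flat lengths by $m$. Its critical values are among the $v_i$. The components of $R_m^{-1}(\Delta_i)$ are discs of radius $r/m$. Those centered at a vertex are mapped with degree one. The others are round Euclidean discs, mapped with degree three. Images in $S$ of torsion points of the torus will be called \emph{rational}. They are dense, and each is sent to a vertex by $R_m$ when $m$ is sufficiently divisible.

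\section{Expansion, suspension and duality.}

\subsection{A self-dual expanding map.}

\subsubsection{A non-Hausdorff surface.}
Let $T\to S^2$ be the double covering branched at the ends of two disjoint arcs $I_1,I_2$. Let $\alpha\subset T$ be a lift of a small circle surrounding $I_1$. Let $\beta$ be a lift of a circle that crosses each $I_j$ once and meets the first circle twice. Then $\alpha$ and $\beta$ meet once, and each is mapped injectively. The preimage of $I_j$ consists of two arcs, one of which misses $\alpha\cup\beta$. Cross-glue a copy of $S^2$ along that arc, for $j=1,2$. We obtain a branched covering $\tau$ of $S^2$ by a torus. It has four critical points, all of degree three, and it still embeds each of $\alpha$ and $\beta$.

Remove from this torus a small disc which is embedded by $\tau$ and misses $\alpha\cup\beta$. Take three copies $T_i$ of the result, with curves $\alpha_i,\beta_i$. After composition with an orientation preserving diffeomorphism $S^2\to S$, the map $\tau$ identifies a collar of $\partial T_i$ with a collar of $\partial\Delta_i$ in $\Delta_i$. This defines a closed surface and a branched covering
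$$\Sigma=S^\circ\cup T_1\cup T_2\cup T_3,\qquad\pi:\Sigma\to S.$$

Choose thin closed annuli $N(\alpha_i)$, $N(\beta_i)$ about the curves, near each of which $\pi$ is injective. Their boundary components will be called \emph{seams}. Remove the interior of each $N(\alpha_i)$. To each resulting boundary circle attach a \emph{cap}: a copy of the disc in $S$ which is bounded by the image of that circle and contains $\pi(N(\alpha_i))$. This gives a sphere $\Sigma_-$, in which $T_i$ has become a disc $B_i$. The same operation on the $\beta_i$ gives a sphere $\Sigma_+$, in which $T_i$ has become a disc $U_i$.

Put $\Sigma_\alpha=\Sigma-\bigcup N(\alpha_i)$ and $\Sigma_\beta=\Sigma-\bigcup N(\beta_i)$. Let $\cO$ be the non-Hausdorff oriented surface obtained by gluing $\Sigma_-$ to $\Sigma$ along $\Sigma_\alpha$, and $\Sigma_+$ to $\Sigma$ along $\Sigma_\beta$. A Riemannian metric on $\Sigma$ extends over the caps and gives a metric on $\cO$.

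The map $\pi$ extends to $\cO$. It is an orientation preserving local diffeomorphism except at twelve points, of degree three. After composing $\pi$ with a diffeomorphism of $S$, we may assume that its critical values are rational and different from the $v_i$, and that no seam is mapped through a $v_i$.

A \emph{small disc} is a closed disc in $\Sigma$ or $\Sigma_\pm$ that misses the seams. It is contained in or disjoint from each of the three surfaces. So a map defined on $\cO$ can be modified freely in the interior of a small disc.

\subsubsection{A three-manifold.}
Let $\cP\subset\cO\times\R$ be the union of
$$\Sigma_-\times(0,1),\quad\Sigma_\alpha\times(0,3),\quad\Sigma\times(2,3),\quad\Sigma_\beta\times(2,5),\quad\Sigma_+\times(4,5),$$
and denote the last coordinate by $t$. The parts $t<2$, $1<t<4$ and $t>3$ are open in $\Sigma_-\times\R$, $\Sigma\times\R$ and $\Sigma_+\times\R$. Thus $\cP$ is a Hausdorff oriented $3$-manifold. It is the interior of a compact manifold, and it has the homotopy type of $\Sigma$ with the twelve caps attached. That complex is simply connected and has Euler characteristic $8$, so it is homotopy equivalent to a wedge of seven $2$-spheres.

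The fibres of $\cP\to\cO$ are intervals. By a partition of unity, every map from a Hausdorff surface to $\cO$ lifts to $\cP$, and a lift given near a closed set can be extended. Let $E=T\cP/\langle\partial_t\rangle$ be the pullback of $T\cO$, with its metric and orientation.

The group $H=H_2(\cP;\Z)$ has the basis
$$\sigma=[\Sigma_-],\qquad x_i=[T_i-B_i],\qquad z_i=[U_i-B_i]\qquad(i=1,2,3).$$
Choose an interior point of $S^\circ$, of one cap in each $B_i$, and of one cap in each $U_i$, avoiding the points $\pi^{-1}(v_j)$. Intersection with the fibres over these points gives seven functionals $\omega_0,\omega_i^-,\omega_i^+$ on $H$. Their nonzero values on the basis are
$$\omega_0(\sigma)=\omega_i^-(\sigma)=1,\qquad\omega_i^-(x_i)=\omega_i^-(z_i)=-1,\qquad\omega_i^+(z_i)=1.$$
They therefore form a basis of $H^*$.

The Euler class $e$ of $E$ satisfies $e(\sigma)=2$, $e(x_i)=-2$ and $e(z_i)=0$. Put $y_i=\sigma+x_i+z_i$. The $y_i$ and $z_i$ form a basis of $K=\ker e$.

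\subsubsection{Two lemmas on discs.}
The first lemma removes branch points of odd degree.

\begin{lem}\label{odd}
For every $j\geq0$ there are a disc $Y_{i,j}$ and an orientation preserving local diffeomorphism $Y_{i,j}\to\cO$ which, near the boundary, covers the collar of $\partial\Delta_i$ with degree $2j+1$. The disc is made of the pieces of one copy of $B_i$, $j$ copies of $T_i$ and $j$ copies of $U_i$.
\end{lem}

\begin{proof}
Take $Y_{i,0}=B_i$, and let $j\geq1$. There are disjoint proper arcs $a,b\subset T_i$ which cut $T_i$ into a disc, with $a$ disjoint from $N(\alpha_i)$ and $b$ disjoint from $N(\beta_i)$. To see them, view the torus as a square with the hole at its corners and with $\alpha_i,\beta_i$ crossing at its center. The arc $a$ also lies in $B_i$ and cuts it into two halves. Likewise $b$ cuts $U_i$ into two halves.

Glue $j$ copies of the cut $T_i$ in a row along their $a$-sides. Attach the appropriate halves of $B_i$ to the two free $a$-sides, and the appropriate halves of $j$ copies of $U_i$ to the $2j$ free $b$-sides. The result is a disc. In $\cO$, the surface $T_i$ coincides with $B_i$ near $a$ and with $U_i$ near $b$, so the evident map is a local diffeomorphism. Each of the $2j+1$ surfaces used contributes once to the degree of the boundary.
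\end{proof}

Suppose that a branched map to $S$ has odd local degrees and has its critical values among the $v_i$. A disc in the preimage of $\Delta_i$ which covers $\Delta_i$ with degree $2j+1$ can be replaced by $Y_{i,j}$. We say that it has been \emph{resolved}. When $j=0$ we may use $U_i$ in place of $B_i$. Resolving all such discs gives a local diffeomorphism to $\cO$ and does not change the topology of the source.

We say that a map \emph{expands by} $\lambda$ if its derivative multiplies the length of every vector by at least $\lambda$.

\begin{lem}\label{squeeze}
Let $\psi:D^2\to\cO$ be a local diffeomorphism which expands by $\lambda$ on the annulus $|z|\geq1/2$. Then $\psi$ can be reparametrized, without change near the boundary, so as to expand by $\lambda/3$ everywhere.
\end{lem}

\begin{proof}
For small $\eta>0$, let $q$ be a radial diffeomorphism of $D^2$ with $\|Dq\|\leq3$, equal to $z\mapsto\eta z$ for $|z|\leq1/2$ and to the identity near the boundary. Then $\psi\circ q^{-1}$ expands by $\lambda/3$ on the image under $q$ of the annulus. On the rest it expands by a constant times $1/\eta$.
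\end{proof}

\subsubsection{The model.}

\begin{prop}\label{model}
There is a local diffeomorphism $f:\cP\to\cP$, with relatively compact image, such that:

a. $Df(\partial_t)=\varepsilon\partial_t$ with $0<\varepsilon<1$, and the induced map on $E$ preserves orientation and expands by $2$.

b. $f_*:H\to H$ is invertible and is conjugate in $GL(H)$ to its inverse.

c. There are a surjection $\chi:H\to\Z^2$ and a matrix $A\in SL_2(\Z)$ of trace greater than $2$ with $\chi\circ f_*=A\circ\chi$.
\end{prop}

\begin{proof}
We construct an orientation preserving local diffeomorphism $g:\cO\to\cO$ which expands by $2$, together with a lift $(g,h):\cO\to\cP$. The lift has compact image, so for small $\varepsilon$ the formula
$$f(x,t)=(g(x),h(x)+\varepsilon t)$$
defines a map satisfying a. Write $g_*$ for the induced map $f_*$ on $H$.

\subsubsection*{Expansion.}
Resolve $R_m$ to obtain a local diffeomorphism $\widehat R_m:S\to\cO$. On the round components of $R_m^{-1}(\Delta_i)$, use a similarity of ratio $m$ followed by one fixed parametrization of $Y_{i,1}$ by the Euclidean disc of radius $r$. Then, outside the three discs of radius $r/m$ about the vertices, $\widehat R_m$ expands the flat metric by $\kappa m$, where $\kappa>0$ does not depend on $m$.

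Choose disjoint small discs, parametrized by $D^2$ and independent of $m$. They are centered at the critical points of $\pi$, at the points of $\pi^{-1}\{v_1,v_2,v_3\}$, and at the seven points defining the functionals $\omega$. Outside the inner halves $|z|<1/2$ of these discs, $\widehat R_m\circ\pi$ expands by a constant times $m$, for large $m$.

Take $m$ large and divisible enough that $R_m$ sends all critical values of $\pi$ to vertices. At a critical point of $\pi$, the map $R_m\circ\pi$ has degree nine. The component of the preimage of $\Delta_i$ around that point lies in the inner half of the chosen disc. Resolve it by $Y_{i,4}$. We now have a local diffeomorphism $\cO\to\cO$. For large $m$, Lemma \ref{squeeze}, applied in each chosen disc, makes it expand by $2$ everywhere. Call the result $g_0$. To lift it to $\cP$, lift $\widehat R_m$, compose with $\pi$, and extend over the chosen discs.

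Fix such an $m$. Lemma \ref{squeeze} uses only the outer annulus. So the inner half of any chosen disc may be replaced by an arbitrary immersed disc with the same collar, and expansion by $2$ can still be arranged.

\subsubsection*{Changing the action on homology.}
Let $\omega$ be one of the seven functionals and $D$ the corresponding disc. Suppose that the map on $D$ is replaced by another, and that the difference of the two lifted discs represents $a\in H$. Then the action on $H$ changes by $a\otimes\omega$.

We may assume $m$ so large that the inner half of $D$ contains a triangle mapped by $R_m\circ\pi$ onto a face of $S$, together with the discs to be resolved at its vertices. Before resolving, cross-glue spheres along the edges of this triangle, in one of two ways.

First, along the edge over $v_1v_2$, glue the double covering of $S$ branched at $v_1$ and $v_2$. The local degrees at the two ends increase by two, and two unramified points appear over $v_3$. After resolution, the number of points mapped to each of our seven marked points changes as follows. It increases by $2$ for $\omega_0$ and $\omega_3^-$, increases by $1$ for $\omega_1^+$ and $\omega_2^+$, and is otherwise unchanged. So $a=y_1+y_2$. If one of the new points over $v_3$ is resolved by $U_3$, then $a=y_1+y_2+z_3$. The other edges are treated symmetrically.

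Second, along the same edge, glue the cubic Chebyshev polynomial. It has degrees $(2,1)$ over $v_1$, $(2,1)$ over $v_2$ and $(3)$ over $v_3$, and we use the arc joining its two points of degree two. All local degrees remain odd. The count increases by $3$ for $\omega_0$ and by $1$ for each $\omega_i^\pm$. So $a=y_1+y_2+y_3$.

The source remains a disc, and the operations can be repeated. We can therefore realize any $a$ in the semigroup $\Gamma$ generated by the seven classes
$$y_i+y_j,\qquad y_i+y_j+z_l\quad(\{i,j,l\}=\{1,2,3\}),\qquad y_1+y_2+y_3.$$
These classes generate $K$ as a group. Their sum is $u=5\sum y_i+\sum z_i$. Consequently, any sequence in $K$ of the form $N^2u+O(N)$ lies in $\Gamma$ for large $N$.

\subsubsection*{Choice of the matrix.}
Let $\ell$ be the sum of the seven functionals, and put $\ell'=\omega_1^+-\omega_3^+$ and $w=z_1-z_2$. Then
$$\ell(u)=45,\qquad\ell'(u)=0,\qquad\ell(w)=0,\qquad\ell'(w)=1.$$
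For a positive integer $N$, define elements of $GL(H)$ by
$$L_1=I+N\,u\otimes\ell',\qquad L_2=I+N\,w\otimes\ell,\qquad L=L_1L_2=N^2u\otimes\ell+O(N).$$
We have $e\circ L=e$ because $u,w\in K$. Also $e\circ(g_0)_*=e$, because $g_0$ is an orientation preserving local diffeomorphism. Since the seven functionals form a basis of $H^*$, it follows that
$$L-(g_0)_*=\sum_\omega a_\omega\otimes\omega,\qquad a_\omega\in K,\qquad a_\omega=N^2u+O(N).$$
For large $N$ all the $a_\omega$ lie in $\Gamma$. Modifying $g_0$ in the seven discs gives $g$ with $g_*=L$.

The involution $J=I-2w\otimes\ell'$ satisfies $JL_iJ=L_i^{-1}$ for $i=1,2$. So $L=(L_1J)(JL_2)$ is a product of two involutions, which proves b.

Finally, $\chi=(\ell',\ell)$ sends $w$ to $(1,0)$ and $x_1$ to $(0,-1)$, so it is onto. It satisfies $\chi L=A\chi$ with
$$A=\begin{pmatrix}1&0\\45N&1\end{pmatrix}\begin{pmatrix}1&N\\0&1\end{pmatrix}.$$
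This proves c.
\end{proof}

\subsection{Separating two plane fields.}

\begin{lem}\label{separate}
Let $\cS$ and $\cU$ be continuous plane fields of rank $s$ on a closed $n$-manifold $Q$, with $2s\leq n-2$. Assume that $\cU$ is homotopic, through plane fields, to a field independent of $\cS$. Then there is a diffeomorphism $\varphi$, isotopic to the identity, such that $\varphi_*\cS$ and $\cU$ are independent.
\end{lem}

\begin{proof}
Fix a Riemannian metric. It suffices to prove the following.

\smallskip
$(*)$ \emph{If $\cS$ and $\cU$ are independent, there is a $\varphi$ isotopic to the identity such that every nonzero vector of $\varphi_*\cS$ makes an angle at least $\pi/6$ with $\cU$.}
\smallskip

Indeed, divide the given homotopy into steps which move the planes by less than $\pi/6$, and apply $(*)$ before each step.

We first work in a contractible open set $\Omega\subset\R^s\times\R^{n-s}$, with coordinates $(\xi,y)$. Assume that the projection $p$ to $\R^{n-s}$ is injective on $\cS$. Let $b:\Omega\to[0,1]$ have compact support. The orthogonal complement of $p(\cS)$ in $\R^{n-s}$ is a trivial bundle of rank at least two. Let $Z,Z'$ be close smooth approximations to two orthonormal sections of it, and put
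$$\varphi(\xi,y)=\bigl(\xi,\ y+\eta\,b\,(\cos(\xi_j/\eta)Z+\sin(\xi_j/\eta)Z')\bigr).$$
For small $\eta$ this map is, for each $\xi$, $C^1$-close to the identity in $y$. So it is a compactly supported diffeomorphism, isotopic and $C^0$-close to the identity. For a unit vector $v\in\cS$, the $\xi$-component of $D\varphi(v)$ is that of $v$, and its $y$-component is
$$p(v)+b\,v_j\,(-\sin(\xi_j/\eta)Z+\cos(\xi_j/\eta)Z')+O(\eta).$$
Thus $|p(v)|^2$ increases by $b^2v_j^2$, up to an arbitrarily small error.

Do this for $j=1,\dots,s$, each time with the plane field just obtained. Up to an arbitrarily small error, the angle between a vector of $\cS$ and $\R^s\times0$ does not decrease, and it becomes at least $\pi/4$ where $b=1$.

Now let $a>0$ be the least angle between $\cS$ and $\cU$ on $Q$, and put $\delta=\min(a,\pi/12)/(4n+8)$. Take a fine triangulation of $Q$. We may assume that each open vertex star of its barycentric subdivision lies in a chart in which angles with $\cU$ differ by at most $\delta$ from Euclidean angles with $\R^s\times0$. The stars fall into $n+1$ families of pairwise disjoint contractible sets. Choose the functions $b$ so that the interiors of the sets $\{b=1\}$ cover $Q$.

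Apply the local construction to one family after another, with errors less than $\delta$. Take the displacements so small that every point lies in some set $\{b=1\}$ when the turn of that set comes. Each round lowers an angle with $\cU$ by at most $3\delta$, so the injectivity needed for the next round persists. For each vector, some round raises the angle to at least $\pi/4-2\delta$. The final angle is at least $\pi/4-(3n+2)\delta\geq\pi/6$.
\end{proof}

\subsection{The main theorem.}

\begin{theo}\label{main}
Let $c\geq4$ and $k\geq c+2$. There is a simply connected closed manifold of dimension $n=3k+c+2$ which carries a quasi-Anosov diffeomorphism. In particular, such manifolds exist for $n=24$ and for every $n\geq30$.
\end{theo}

\begin{proof}
Put $s=k+c+1$, so that $n-s=2k+1$ and $2s\leq n-2$. The proof has five steps.

\subsubsection*{Suspension.}
Let $f$ be given by Proposition \ref{model}. Choose a compact submanifold $P\subset\cP$ whose complement is an open collar and whose interior contains the closure of $f(\cP)$. Let $\theta:P\to\Int D^c$ be an embedding. (It exists because $P$ is a simply connected $3$-manifold with boundary, hence a punctured sphere; concretely, filling the six cavities of $\cP$ gives $S^2\times(0,5)$ with three cancelling pairs of handles.) Since $f$ is locally injective, $|\theta(x)-\theta(x')|$ is bounded below on the pairs $x\neq x'$ in $P$ with $f(x)=f(x')$. So for small $\delta>0$,
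$$\Phi(x,y)=(f(x),\theta(x)+\delta y)$$
embeds $P\times D^c$ in its interior.

Let $\Phi_i$ be the self-embedding of $P^k\times D^c$ which acts by $\Phi$ on the $i$-th factor and on $D^c$. Put $F=\Phi_k\circ\cdots\circ\Phi_1$. Round the corners of $P^k\times D^c$ slightly, to obtain $V$ with $F(V)\subset\Int V$.

The map $F$ acts by $f$ on each factor $P$. It preserves the bundle $\cS_0$ spanned by $\R^c$ and the $k$ fields $\partial_t$. Its action there is triangular, with diagonal entries $\delta^k$ and $\varepsilon$, so $\cS_0$ is exponentially contracted. The quotient
$$TV/\cS_0=E_1\oplus\cdots\oplus E_k,$$
where $E_i$ is the pullback of $E$ from the $i$-th factor, is expanded by $2$.

\subsubsection*{The dual repeller.}
We have $[P,P]=\operatorname{End}(H)$. By Lemma \ref{emb}a with $j=1$, acting on the $i$-th factor and on $D^c$ defines a homomorphism $\iota_i:GL(H)\to\cE(V)$. By the case $j=2$, the images of different $\iota_i$ commute. So $\iota=\iota_k\cdots\iota_1$ is a homomorphism, and $[F]=\iota(f_*)$.

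By Proposition \ref{model}b and Lemma \ref{emb}b, there are diffeomorphisms $\gamma,\psi$ of $V$ such that $F$ is isotopic to $\gamma$ and $F'=\psi F\psi^{-1}$ is isotopic to $\gamma^{-1}$.

Let $B=V\cup\overline V$ be the double of $V$, and regard $F'$ as a map of $\overline V$. We may take $\gamma$ to be a product near $\partial V$. Compose its double with a push along a bicollar of $\partial V$ toward $V$. This gives a diffeomorphism $G_1$ of $B$ with $G_1(V)\subset\Int V$, and hence $G_1^{-1}(\overline V)\subset\Int\overline V$. These two restrictions are isotopic to $F$ and $F'$ respectively. By isotopy extension there are diffeomorphisms $\mu$ and $\nu$, isotopic to the identity and supported in $\Int V$ and $\Int\overline V$, such that $G_0=\mu G_1\nu^{-1}$ satisfies
$$G_0|V=F,\qquad G_0^{-1}|\overline V=F'.$$

Put $\Lambda_0=\bigcap_jF^j(V)$ and $\Lambda_0^*=\bigcap_j(F')^j(\overline V)$. Every orbit outside these two sets goes from $\Lambda_0^*$ to $\Lambda_0$. The quotient
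$$Q_0=(B-\Lambda_0-\Lambda_0^*)/G_0$$
is obtained from $V-\Int F(V)$ by identifying its two boundary components through $F$. By Lemma \ref{emb}b, it is the mapping torus of a diffeomorphism of $\partial V$.

\subsubsection*{A torus extension.}
View $\chi$ as a class in $H^2(P;\Z^2)$. Pull it back to $B$ by the folding map $B\to V$ followed by the first projection. Let $M\to B$ be the principal $T^2$-bundle with this class. It is the double of its restriction to $V$.

The manifold $B$ is simply connected, and $\pi_2(B)\to\pi_1(T^2)$ is onto because $\chi$ is onto. Hence $M$ is a simply connected closed $n$-manifold. Since $G_0$ is isotopic to the double of $\gamma$, it acts on the class of the bundle by $A$. It therefore lifts to a diffeomorphism $G$ of $M$ with
$$G(p\cdot z)=G(p)\cdot Az\qquad(p\in M,\ z\in T^2).$$
Let $\Lambda,\Lambda^*\subset M$ be the preimages of $\Lambda_0,\Lambda_0^*$.

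The derivative of $G$ acts on the rank $n$ bundle $\cA=TM/T^2$ over $B$. This bundle is an extension of $TB$ by the two vertical eigenlines of $A$, whose eigenvalues are $\lambda>1$ and $\lambda^{-1}$. Over $B-\Lambda_0^*$, let $\cS\subset\cA$ be the set of vectors with bounded forward orbit.

We describe $\cS$ over $V$. Such a vector must project into $\cS_0$. Over $\cS_0$, modulo the contracting vertical line, a splitting puts the derivative in the form
$$(v,w)\mapsto(DF(v),\ \lambda w+b(v)),$$
where $w$ is the expanding vertical component. This has a bounded forward orbit exactly when $w=-\sum_{j\geq0}\lambda^{-j-1}b(DF^jv)$, and then the orbit decays exponentially. So $\cS$ is a continuous invariant bundle of rank $s$, exponentially contracted over $V$. There are invariant exact sequences over $V$
\begin{equation}\label{ext}
0\to\R\to\cS\to\cS_0\to0,\qquad0\to\R\to\cA/\cS\to\bigoplus_iE_i\to0,
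\end{equation}
with $G$ acting on the two lines by positive constants.

In the same way, the vectors with bounded backward orbit form a continuous bundle $\cU$ of rank $s$ over $B-\Lambda_0$. The bundles $\cA$, $\cS$ and $\cU$ descend to $Q_0$. They pull back to the tangent bundle, and to two plane fields, of the closed manifold
$$Q=(M-\Lambda-\Lambda^*)/G.$$

\subsubsection*{Independence up to homotopy.}
We claim that, after replacing $G$ by a power, $\cU$ is homotopic over $Q_0$ to a subbundle of $\cA$ independent of $\cS$.

Let $V_F=V\times[0,1]/(x,0)\sim(F(x),1)$, and define $P_f$ similarly. The invariant bundles over $V$ give bundles over $V_F$. Among them $\cS$ is trivial, because it has a filtration with trivial quotients on which $G$ acts by positive constants.

The bundle $E_i$ is pulled back from an oriented plane bundle over $P_f$, which has the homotopy type of a $3$-complex. Restriction $H^2(P_f;\Z/2)\to H^2(P;\Z/2)$ is injective, since $H^1(P;\Z/2)=0$. Also $w_2(E)=w_2(P)=0$. A spin bundle of rank three over a $3$-complex is trivial, so $E_i\oplus\R$ is trivial. By \eqref{ext} and induction on the number of summands, $\cA/\cS\cong\R\oplus E_1\oplus\cdots\oplus E_k$ is trivial over $V_F$.

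Choose a function from $V-\Int F(V)$ to $[0,1]$ equal to $0$ on $\partial V$ and to $1$ on $F(\partial V)$. Its graph defines a map $Q_0\to V_F$. Pulling back, we obtain a framing of $\cA$ over $Q_0$ whose first $s$ vectors span $\cS$, and whose restriction to $\partial V$ extends over $V$. Likewise, $\cU$ has a frame over $Q_0$ whose restriction to $\partial V$ extends over $\overline V$. In the chosen framing of $\cA$, this frame is a map
$$\zeta:Q_0\to\mathrm{St},$$
where $\mathrm{St}\simeq SO(n)/SO(2k+1)$ is the space of $s$-frames in $\R^n$. It suffices to make $\zeta$ null-homotopic, since the vectors numbered $s+1,\dots,2s$ span a bundle independent of $\cS$.

First consider $\zeta|\partial V$. Let $\rho$ be the derivative of the involution exchanging the two halves of $M$. The frame $\rho\zeta$ extends over $V$. It is null-homotopic, because $V$ has the homotopy type of a $2k$-complex and $\mathrm{St}$ is $2k$-connected. Along $\partial V$, the map $\rho$ is a family of linear reflections of $\R^n$. The space of reflections has the homotopy type of $\R P^{n-1}$, while $\partial V$ is simply connected of dimension $n-3$. So this family is null-homotopic, and hence so is $\zeta|\partial V$.

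We may thus assume that $\zeta$ is constant on the fibre $\partial V$ of the mapping torus $Q_0$. It then defines an element $x$ of the group
$$\Pi=\pi_1(\operatorname{Map}(\partial V,\mathrm{St}),\text{const}).$$
The rational homotopy of $SO(n)/SO(2k+1)$ lies in degrees at least $\min(4k+3,n-1)=n-1$. So $\pi_i(\mathrm{St})$ is finite for $i\leq n-2$, and $\Pi$ is finite.

Replacing $G$ by $G^m$ replaces $Q_0$ by its cyclic $m$-fold covering. It replaces $x$ by $x\cdot\vartheta(x)\cdots\vartheta^{m-1}(x)$, where $\vartheta$ is the automorphism of $\Pi$ induced by the monodromy. This product is trivial when $m$ is the order of $\vartheta$ times $|\Pi|$. The claim follows. From now on $G$ denotes this power.

\subsubsection*{Regluing.}
By Lemma \ref{separate}, there is an isotopy $\varphi_t$ of $Q$, starting at the identity, such that $(\varphi_1)_*\cS$ and $\cU$ are independent. Lift it to an isotopy of $\widetilde Q=M-\Lambda-\Lambda^*$ commuting with $G$, and let $\varphi$ be its final map.

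Multiply the generating vector field by a function with values in $[0,1]$, equal to $1$ near $\Lambda$ and to $0$ near $\Lambda^*$. The new field is bounded in a complete metric lifted from $Q$. It therefore integrates to a diffeomorphism $\Theta$ of $\widetilde Q$ which equals $\varphi$ near $\Lambda$ and the identity near $\Lambda^*$. The map $\Theta^{-1}G\Theta$ agrees with $G$ near both ends of $\widetilde Q$. It thus extends to a diffeomorphism $G'$ of $M$ which equals $G$ near $\Lambda\cup\Lambda^*$.

Let $v$ be a vector with bounded $DG'$-orbit. Suppose first that it is based on $\Lambda$. Then it lies in $\cS$, and vectors of $\cS$ over $\Lambda$ grow exponentially in the past. So $v=0$. The same holds on $\Lambda^*$.

Suppose now that $v$ is based in $\widetilde Q$. For large $j$, the vector $(DG')^jv$ is based where $G'=G$ and $\Theta=\varphi$, and it lies in $\cS$. As $\varphi_*\cS$ is $G$-invariant, this gives $D\Theta(v)\in\varphi_*\cS$. Looking at the past gives $D\Theta(v)\in\cU$. Hence $v=0$, and $G'$ is quasi-Anosov.

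The values $(k,c)=(6,4)$ give $n=24$. The values $k\geq8$ with $c=4,5,6$ give all $n\geq30$.
\end{proof}

By \S\ref{qa} we obtain the following.

\begin{cor}
For $n=24$ and every $n\geq30$, there is a simply connected closed $n$-manifold which carries a nonempty $C^1$-open set of expansive diffeomorphisms.
\end{cor}

\begin{rem}
a. The torus extension cannot be omitted from this construction. The Euler class of $E_1\oplus\cdots\oplus E_k$ is nonzero on $P^k\times\{\text{point}\}\subset\partial(P^k\times D^c)$, whereas the unstable bundle of the repeller of $G_0$ is trivial. So no regluing of $G_0$ makes the two fields independent. A single additional expanding line is enough to untwist all $k$ summands.

b. Ma\~n\'e showed that a quasi-Anosov diffeomorphism can be realized as the restriction of a diffeomorphism of a larger manifold to an invariant submanifold which is a hyperbolic set \cite{Mane2}. Thus a simply connected closed manifold of positive dimension can be a hyperbolic set.

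c. The unstable dimension is $2k+1$ on $\Lambda$ and $k+c+1$ on $\Lambda^*$. The difference $k-c$ is exactly the room used in Lemma \ref{separate}. For this reason the method does not bear on the existence of Anosov diffeomorphisms on simply connected manifolds.
\end{rem}

\end{document}
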